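\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathfrak s}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\FF}{\mathbf F}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\PD}{\operatorname{PD}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}

\title{Contractible $4$-manifolds that cannot be displaced}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a compact contractible submanifold of the K3 surface that meets its image under every diffeomorphism, although it lies in a topological ball. We also find pairs of corks, and pairs of null-homologous tori, that can be made disjoint by a topological isotopy but not by a smooth one. If the tori were disjoint, we could do surgery on both at once. We show that the resulting manifold would violate a quadratic relation among Seiberg--Witten invariants, which comes from $U(2)$ monopoles with two spinors.
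\end{abstract}
\maketitle

\section{Introduction}
A basic problem in $4$-dimensional topology is to locate, inside a closed manifold, the places where its smooth structure can be changed. In the simply connected case the changes take place in {\em corks}: compact contractible submanifolds that are cut out and reglued~\cite{akbulut,cfhs,matveyev}. Akbulut and Ruberman~\cite{AR} used corks to build absolutely exotic contractible manifolds, Gompf~\cite{gompf} found corks of infinite order, and exotic $4$-balls have now been announced (see~\cite{verjovsky} for an account). Less is known about how different corks sit relative to one another. Melvin and Schwartz~\cite{MS} showed that any finite list of smooth structures can be obtained by twisting pairwise disjoint corks, but their method chooses the corks. One may ask whether two {\em given} corks can be pulled apart.

Homotopy theory offers no obstruction, and neither does the topological category when the complements are simply connected. In this paper we show that there is a smooth obstruction. Let $X$ be the K3 surface.

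\begin{thm}\label{T:main}
There is a compact contractible smooth $4$-manifold $V\subset X$, with simply connected complement, such that $f(V)\cap V\neq\emptyset$ for every diffeomorphism $f$ of $X$. On the other hand, $V$ lies in a topological ball, and so can be moved off itself by a topological isotopy.
\end{thm}

Theorem~\ref{T:main} follows from a statement about surfaces. The usual smooth lower bounds for intersections of surfaces come from the adjunction inequality, and require the surfaces to be homologically essential. Our surfaces are null-homologous, but they intersect as though they were not. Fix an elliptic fibration of $X$, with fiber $F$.

\begin{thm}\label{T:tori}
There is a smooth torus $T\subset X$, lying in a compact contractible submanifold $W$ with simply connected complement, that has the following property. If $f$ and $g$ are diffeomorphisms of $X$ and $f(T)\cap g(T)=\emptyset$, then $f_*[F]\cdot g_*[F]=0$.
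\end{thm}

The manifold $W$ is one of Gompf's corks. Thus when $[F]\cdot g_*[F]\ne0$, the corks $W$ and $g(W)$, and the tori inside them, can be separated topologically but not smoothly. Hoffman and Sunukjian~\cite{HS} used surgery on a single torus of this kind to show that it is exotically knotted. We use surgery on two at once. The Seiberg--Witten invariant is linear in each surgery coefficient, and we get a contradiction from a constraint that is not linear.

These results are about the position of corks. They produce no new exotic manifolds, and since the method needs $b^+\geq2$ it says nothing about $S^4$ or $\C\mathrm P^2$.

The constraint is proved in the last two sections, and several of the ideas used there are borrowed. Localizing a circle action on non-abelian monopoles is the strategy of Pidstrigach--Tyurin~\cite{PT} and Feehan--Leness~\cite{FL}. Emptying a $U(2)$ moduli space by switching off the trace of the quadratic term is an idea of Zentner~\cite{zentner}. Two-valued harmonic spinors appear as limits of monopoles in the work of Haydys--Walpuski~\cite{HW} and Taubes~\cite{taubes}. Along the way we recover the simple type theorem for the manifolds that we need; for that theorem see the recent preprints~\cite{simple1,simple2}, which we do not use.

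\subsection{Invariants and surgery on tori}
We recall some standard facts and set our notation. Let $Z$ be a closed connected oriented smooth $4$-manifold with $b^+\geq2$. The Seiberg--Witten moduli space $M(\s)$ of a spin$^c$ structure $\s$ has dimension $d(\s)=\frac14(c_1(\s)^2-2\chi-3\sigma)$, and is empty for all but finitely many $\s$. It lies in the space $\B^*(\s)$ of irreducible configurations. When $b_1=0$ the rational cohomology of this space is $\Q[U]$, and $\SW(\s)=\langle U^{d(\s)/2},[M(\s)]\rangle$, taken to be $0$ if $d(\s)$ is odd or negative. For $K\in H^2(Z;\R)$ we put
$$
\overline{\SW}(K)=\sum_{c_1(\s)=K}\SW(\s).
$$

Let $T\subset Z$ be a torus with trivial normal bundle, $\mu$ its meridian, and $\lambda\subset\partial\nu T$ a push-off of an essential simple curve on $T$. We write $Z_n$ for the result of regluing $T^2\times D^2$ with meridian $\mu+n\lambda$. Suppose that $b^+(Z-\nu T)\geq2$, and let $\mathfrak t$ be a spin$^c$ structure on $Z-\nu T$ with $c_1=0$ on the boundary. The product formula of Morgan, Mrowka and Szab\'o~\cite{MMS} says that
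\begin{equation}\label{E:MMS}
\sum_{\s|_{Z-\nu T}=\mathfrak t}\SW_{Z_n}(\s)\quad\text{is an affine function of }n,
\end{equation}
for a choice of homology orientations that does not depend on $\mathfrak t$.

\section{Constructing the submanifolds}\label{S:construct}
We first explain why the topological assertions follow from the simple connectivity of the complements. Then we build $T$ and $W$, and show how to put several copies of $W$ inside one contractible manifold.

\begin{lemma}\label{L:ball}
A compact contractible smooth $4$-manifold $V\subset X$ with simply connected complement lies in the interior of a locally flat topological ball.
\end{lemma}
\begin{proof}
The manifolds $X-\operatorname{int}V$ and $X\#(-V)$ are smooth and simply connected. They have the same intersection form, and the same homology sphere as boundary. So they are homeomorphic relative to the boundary~\cite{freedman,boyer}. Gluing $V$ back in gives a homeomorphism $X\to X\#(V\cup-V)$ that takes $V$ into the second summand, which is a topological $4$-sphere.
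\end{proof}

\subsection{A torus in a cork}
We take the fibration on $X$ to have a section and $24$ nodal fibers, whose vanishing cycles along a system of disjoint paths are alternately the two factors of $F=S^1\times S^1$. In particular $X-\nu F$ is simply connected. Write $\nu F=S^1\times J$, and identify $J=S^1\times D^2$ with the exterior of an unknot $O\subset S^3$, so that $S^1\times\mathrm{pt}$ is a meridian of $O$ and $\mathrm{pt}\times\partial D^2$ is its longitude.

Choose $c\subset J$ so that $O\cup c$ is the Whitehead link. We picture $O$ as the boundary of an untwisted band whose ends have been bent around and clasped, and $c$ as a small circle around the middle of the band. Define
$$
T=S^1\times c,
$$
and let $\lambda$ be the longitude of $c$. Surgery along $\mu+n\lambda$ turns $J$ into the exterior of a twist knot with Alexander polynomial $1\pm n(t-2+t^{-1})$, and preserves the longitude. So $X_n$ is a knot surgery along $F$. By Fintushel and Stern~\cite{FS},
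\begin{equation}\label{E:FS}
\overline{\SW}_{X_n}\text{ is supported on }\{0,\pm2\PD[F]\},\qquad |\overline{\SW}_{X_n}(\pm2\PD[F])|=|n|.
\end{equation}
Here $F$ is represented by a fiber in $\partial\nu F$, which lies in both $X$ and $X_n$.

The construction in the next lemma is Gompf's~\cite{gompf}. We repeat it in order to compute the fundamental group of the complement.

\begin{lemma}\label{L:cork}
The torus $T$ lies in a contractible $2$-handlebody $W\subset X$ with simply connected complement. The curve $\lambda$ is null-homologous in $X-T$.
\end{lemma}
\begin{proof}
The small disk bounded by $c$ cuts $O$ into two arcs. Tubing it along one of them gives a punctured torus $\Sigma\subset J$ with boundary $c$; this proves the last statement. Let $\alpha_1\subset\Sigma$ be a meridian of the tube, and let $\alpha_2$ run once along the tube. They meet in one point. Each bounds a disk in $S^3$ that meets $O$ once and has interior disjoint from $\Sigma$: a cross-section of the tube for $\alpha_1$, and half of the band for $\alpha_2$. These disks leave $\Sigma$ on opposite sides, and are meridian disks for the handlebody $S^3-\nu\Sigma$. Since $O$ crosses each disk once, $\pi_1(S^3-\Sigma)$ becomes cyclic when $O$ is killed. By van Kampen's theorem, $\pi_1(X-S^1\times\Sigma)$ is cyclic.

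Choose distinct points $\theta_1,\theta_2\in S^1$, and a point $p$ on the tube away from the $\alpha_i$. The two punctured disks, and a radial arc from $p$ to $\partial J$, give disjoint annuli joining the curves
$$
\theta_1\times\alpha_1,\qquad\theta_2\times\alpha_2,\qquad S^1\times p
$$
to vanishing cycles in three different fibers of $\partial\nu F$. Cap them off by thimbles to get disjoint disks $D_1,D_2,D_3$. There are twelve critical values for each vanishing cycle, so we may choose our three to be well separated in the cyclic order. Join each of them to the next critical value with the same vanishing cycle, by an arc that follows the two paths and meets the three chosen paths only at its initial point. The matching sphere over this arc misses $\nu F$, meets the corresponding $D_i$ transversally once, and misses the other two disks. Hence the meridians of the $D_i$ are trivial in the complement of $(S^1\times\Sigma)\cup D_1\cup D_2\cup D_3$, and this complement also has cyclic fundamental group.

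Let $P$ be obtained from $S^1\times\Sigma$ by ambient surgery along $D_1$ and $D_2$, so that $\partial P=T$. Let $W$ be a regular neighborhood of $P\cup D_3$. It is $P\times I$ with one $2$-handle attached, and so is a $2$-handlebody. Filling $P$ along $S^1\times\mathrm{pt}$ gives the boundary of $D^2\times\Sigma$ with $2$-handles attached along the $\theta_i\times\alpha_i$. Whatever their framings, these cancel the two $1$-handles, so the filling is $S^3$. Thus $P$ is a knot exterior with meridian $\partial D_3$, and $W$ is contractible.

The complement of $P\cup D_3$ is obtained from the complement considered above by adding two $2$-handles, namely the insides of the tubes around $D_1$ and $D_2$. So its fundamental group is cyclic. It is trivial because $H_1(X-W)=0$.
\end{proof}

\subsection{Enclosing several corks}
The following lemma uses the methods of~\cite{cfhs,kirby,MS}.

\begin{lemma}\label{L:enclose}
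Let $W_1,\ldots,W_k\subset X$, $k\ge2$, be contractible $2$-handlebodies with simply connected complements. After a separate isotopy of each $W_i$, they all lie in a compact contractible $V\subset X$ with simply connected complement.
\end{lemma}
\begin{proof}
Put $2$-dimensional spines $\Gamma_i$ of the $W_i$ in general position, and let $\Gamma$ be their union. It has the homotopy type of a graph, so $G=\pi_1(X-\Gamma)$ is perfect. Choose finitely many meridians that generate $G$, including one for each $2$-cell. Let $G_i$ be generated by those that belong to $\Gamma_i$. A finger move of $\Gamma_i$ through $\Gamma_j$ imposes the relation that two prescribed meridians commute~\cite{casson}. So after finitely many such moves, with $i\neq j$, the complex $\Gamma$ is connected and different $G_i$ commute. Each $G_i$ is then normal. Killing the $G_j$ with $j\neq i$ gives $\pi_1(X-\Gamma_i)=1$, so these subgroups generate $G$, and $G_i$ is central. Hence $G$ is abelian, and therefore trivial.

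Shrink the $W_i$ into a regular neighborhood $N$ of $\Gamma$, and build $X$ from $N$ by attaching handles. Let $N_1$ be the union of $N$ and the $1$-handles, and let $N_3$ be the union of the $3$-handles and the $4$-handle. Both are homotopy equivalent to graphs. A $2$-handle $h$ has an attaching word $r(h)\in\pi_1N_1$ and a dual word $r^*(h)\in\pi_1N_3$. Since $X$ and $X-N_1$ are simply connected, each family of words normally generates.

Let $Q\subset\partial N_1$ be the exterior of the attaching circles. The map $\pi_1Q\to\pi_1N_1\times\pi_1N_3$ is onto, since it is onto each factor and sends meridians to the elements $(1,r^*(h))$. Sliding $h'$ over $h$ multiplies $r(h')$ by a conjugate of $r(h)^{\pm1}$, and $r^*(h)$ by a conjugate of $r^*(h')^{\mp1}$. By the surjectivity, we may prescribe the two conjugating elements independently.

For each free generator $y_i$ of $\pi_1N_3$, introduce a cancelling $1/2$-handle pair, with $2$-handle $h_i$. Slide the old $2$-handles over $h_i$ until $r^*(h_i)=y_i$. Then slide the $h_i$ over the old handles until these all have trivial dual word. Now $h_i$ is the cellular boundary of a $3$-handle, so $r(h_i)$ is null-homologous and the old handles kill $H_1(N_1)$. Let $x_j$ be a free basis of $\pi_1N_1$. After slides among the old handles, some of them, say $e_j$, have $r(e_j)$ homologous to $x_j$.

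For each $j$ introduce a cancelling $2/3$-handle pair, whose $2$-handle $k_j$ has $r(k_j)=1$ and has a new generator $z_j$ as dual word. Slide $k_j$ over $e_j$, so that $r(k_j)=r(e_j)$ and $r^*(e_j)=z_j^{-1}$. Sliding $k_j$ twice over an earlier handle $h$, with opposite signs, we can multiply $r(k_j)$ by any element $u\,r(h)u^{-1}\cdot v\,r(h)^{-1}v^{-1}$ and leave all dual words unchanged. Such elements generate the commutator subgroup, so we can achieve $r(k_j)=x_j$. Then $V=N_1\cup\bigcup k_j$ is contractible. Its complement is simply connected, because the duals of the $h_i$ and $e_j$ kill the $y_i$ and $z_j$.
\end{proof}

\section{Proof of Theorems~\ref{T:main} and~\ref{T:tori}}\label{S:proof}
Here is the constraint that we need. Its proof occupies Sections~\ref{S:monopoles} and~\ref{S:relation}.

\begin{theorem}\label{T:constraint}
Let $Z$ be a closed connected oriented smooth $4$-manifold with $b_1=0$, $b^+\geq2$ and even intersection form. If $\overline{\SW}(K)$ and $\overline{\SW}(K')$ are both non-zero, then $K\cdot K'\leq2\chi(Z)+3\sigma(Z)$.
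\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:tori}]
Suppose that $T_1=f(T)$ and $T_2=g(T)$ are disjoint, and that $f_*[F]\cdot g_*[F]\neq0$. Put $K_1=2\PD(f_*[F])$ and $K_2=\pm2\PD(g_*[F])$, with the sign chosen so that $K_1\cdot K_2>0$. Let $M$ be the exterior of $T_1\cup T_2$, and let $\mu_i,\lambda_i$ be the images of $\mu,\lambda$. Write $X_{n,m}$ for the filling of $M$ along $\mu_1+n\lambda_1$ and $\mu_2+m\lambda_2$.

The tori are null-homologous. So $H_2(M)\to H_2(X)$ is onto, and $H_1(M)$ is freely generated by the $\mu_i$. By Lemma~\ref{L:cork}, $\lambda_1=l_1\mu_2$ and $\lambda_2=l_2\mu_1$ in $H_1(M)$, for some integers $l_i$. If $n$ and $m$ are even, then $H_1(X_{n,m})$ has odd order $|1-nml_1l_2|$. Moreover the spin structure of $X$ extends from $M$ over $X_{n,m}$, because the meridians are unchanged mod $2$. The Euler characteristic and signature are those of $X$. So Theorem~\ref{T:constraint} applies to $X_{n,m}$, with $2\chi+3\sigma=0$.

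Let $S_i(n,m)$ be the sum of $\overline{\SW}_{X_{n,m}}(K)$ over the real classes $K$ that agree with $K_i$ on $M$. By~\eqref{E:FS}, $|S_1(n,0)|=|n|$ and $|S_2(0,m)|=|m|$. The $K_i$ vanish on $\partial M$, so~\eqref{E:MMS} applies. It shows that for fixed $n\neq0$ the number $S_1(n,m)$ vanishes for at most one $m$. Likewise, for fixed $m\ne0$, $S_2(n,m)$ vanishes for at most one $n$. Hence both are non-zero at some point of $\{2,4,6\}^2$.

For this $(n,m)$ there are classes $K_i'$ on $X_{n,m}$ that agree with $K_i$ on $M$ and have $\overline{\SW}(K_i')\neq0$. They vanish on $\partial M$, and hence on the two copies of $T^2\times D^2$. The product of two such classes is computed in $M$. Thus $K_1'\cdot K_2'=K_1\cdot K_2>0$, contradicting Theorem~\ref{T:constraint}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The diffeomorphisms of $X$ realize a subgroup of index two in the isometry group of $H_2(X)$~\cite{borcea}, and this subgroup acts irreducibly on $H_2(X;\R)$. So there are diffeomorphisms $g_1,\ldots,g_{22}$ such that the classes $g_{i*}[F]$ span $H_2(X;\R)$. By Lemma~\ref{L:enclose}, after isotopies of the $g_i$ the manifolds $g_i(W)$ lie in a contractible $V$ with simply connected complement. Given $f$, the non-zero class $(fg_1)_*[F]$ pairs non-trivially with some $g_{i*}[F]$. By Theorem~\ref{T:tori}, the torus $fg_1(T)\subset f(V)$ meets $g_i(T)\subset V$. The topological statement is Lemma~\ref{L:ball}.
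\end{proof}

\section{Monopoles with two spinors}\label{S:monopoles}
From now on $Z$ is as in Theorem~\ref{T:constraint}. We will build a compact space with a circle action, whose fixed points are {\em pairs} of Seiberg--Witten solutions. In this section we write down the equations and bound their solutions.

\subsection{The equations}
Fix a metric, and a spin$^c$ structure $\s_0$ with spinor bundles $S^\pm$ and a spin$^c$ connection. If $A$ is a unitary connection on a Hermitian bundle $E$, then on $S^+\otimes E$ we have
$$
D_A^*D_A=\nabla^*\nabla+\tfrac14\mathrm{scal}+\FF_A.
$$
The self-dual curvature term $\FF_A$ is a section of $\mathfrak p(E)=i\mathfrak{su}(S^+)\otimes i\mathfrak u(E)$. We now use $\mu(q)$ for the orthogonal projection of $qq^*$ to $\mathfrak p(E)$. For a line bundle $L$, the Seiberg--Witten equations of $\s_0+c_1(L)$ are $D_Aq=0$ and $\FF_A=\mu(q)+\eta$. We regard $\FF_A$ and $\eta$ here as self-dual forms. The harmonic part of $\FF_A$ depends only on $L$; call it a {\em period}. There are countably many periods and $b^+\geq2$. So we can fix a generic $\eta$ such that
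\begin{equation}\label{E:eta}
\text{the harmonic part of $\eta$ lies on no segment joining two periods.}
\end{equation}

Let $E_0$ be a bundle of rank two. For $\ell\geq0$, let $E_\ell$ be the bundle with the same determinant and with $c_2(E_\ell)=c_2(E_0)-\ell$. A {\em configuration of level $\ell$} is a connection $A$ on $E=E_\ell$ with a pair $\Phi=(\Phi_1,\Phi_2)$ of sections of $S^+\otimes E$. Write
$$
\mu(\Phi_1)+\mu(\Phi_2)=\mu_0(\Phi)+\mu_1(\Phi),
$$
where $\mu_0$ is traceless on $E$ and $\mu_1$ is scalar on $E$. Let $\beta(\Phi)$ be the image of $\Phi_1\otimes\Phi_2$ in $\operatorname{Sym}^2S^+\otimes\det E$. Let $\gamma(\Phi)$ be the traceless part of $\operatorname{tr}_E(\Phi_1\Phi_2^*)$. Put
$$
a=\int_Z|\gamma(\Phi)|^2,\qquad b=\int_Z|\beta(\Phi)|^2.
$$

\begin{lemma}\label{L:cones}
At a point where $\mu_0(\Phi)=0$ and $\Phi\neq0$, one of the following holds.
\begin{enumerate}
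\item[(i)] $\Phi_j=\phi\otimes e_j$ for a unitary frame $e_1,e_2$. Then $\gamma=0$, while $\beta$ and $\mu_1$ are non-zero.
\item[(ii)] $\Phi_j=\phi_j\otimes e$, with $\phi_1$ and $\phi_2$ orthogonal and of equal length. Then $\beta=0$ and $\gamma\neq0$.
\end{enumerate}
In particular $|\Phi|^4\leq C(|\mu_0|^2+|\beta|^2+|\gamma|^2)$ for all $\Phi$.
\end{lemma}
\begin{proof}
In a unitary basis of $S^+$ that diagonalizes $\mu_1$, view $\Phi$ as a pair of maps $P,Q\colon\C^2\to E$. Then $PQ^*=0$ and $PP^*-QQ^*=r\cdot1$, and we may assume $r\geq0$. If $r>0$, then $P$ is invertible, $Q=0$, and we are in case (i). If $r=0$, then $P^*$ and $Q^*$ have equal rank and orthogonal images, so the rank is one. Since $PP^*=QQ^*$, we are in case (ii).
\end{proof}

For a constant $\tau\in[0,1]$, consider the equations
\begin{equation}\label{E:tau}
D_A\Phi=0,\qquad\FF_A=\mu_0(\Phi)+\tau\mu_1(\Phi)+\eta.
\end{equation}
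There are no solutions with $\tau=0$: taking the trace would put the harmonic part of $\eta$ at the midpoint of two periods. The Weitzenb\"ock formula gives $\frac12\Delta|\Phi|^2+|\nabla\Phi|^2+|\mu_0|^2+\tau|\mu_1|^2\leq C|\Phi|^2$. Therefore
\begin{equation}\label{E:energy}
\sup|\Phi|^2+\int_Z\big(|\nabla\Phi|^2+|\mu_0|^2+\tau|\mu_1|^2\big)\leq C\|\Phi\|_{L^2}^2,
\end{equation}
with $C$ independent of $\tau$ and of the level.

A configuration is {\em split} if $A=A_1\oplus A_2$ on $E=L_1\oplus L_2$ and $\Phi_j=q_j$ is a section of $S^+\otimes L_j$. It then has $a=0$, and for $\tau=1$ equation~\eqref{E:tau} is a pair of Seiberg--Witten equations.

\begin{lemma}\label{L:split}
There is an $\epsilon>0$ such that every split solution of~\eqref{E:tau}, for every $\tau\in[0,1]$ and every level, has $b>2\epsilon$.
\end{lemma}
\begin{proof}
Take a sequence with $b\to0$. Lemma~\ref{L:cones} and~\eqref{E:energy} give $\int|\Phi|^4\leq C\int|\Phi|^2+C$. So $\Phi$ and the $F^+_{A_j}$ are uniformly bounded. Since $\ell\geq0$, the square of $c_1(L_1)-c_1(L_2)$ is bounded below, and hence only finitely many line bundles occur. By elliptic estimates a subsequence converges, modulo gauge, to a split solution with $q_1\otimes q_2=0$. By unique continuation one spinor, say $q_2$, is identically zero. Then
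$$
\FF_{A_1}-\eta=\tfrac{1+\tau}2\mu(q_1),\qquad\FF_{A_2}-\eta=\tfrac{\tau-1}2\mu(q_1).
$$
So $\eta=\frac{1-\tau}2\FF_{A_1}+\frac{1+\tau}2\FF_{A_2}$, contrary to~\eqref{E:eta}.
\end{proof}

Fix a smooth $\vartheta\colon[0,\infty)\to[0,1]$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. A {\em monopole} is a solution of~\eqref{E:tau} with
$$
\tau=\tau(\Phi)=\vartheta\Big(\frac b{a+\epsilon}\Big).
$$
Every monopole has $\tau\neq0$, and so has $b>a+\epsilon$. By Lemma~\ref{L:split}, the split monopoles are exactly the pairs of Seiberg--Witten solutions, and $\tau(\Phi)=1$ near them.

The purpose of $\tau(\Phi)$ is to exclude large solutions that resemble case (ii) of Lemma~\ref{L:cones}. The term $\tau|\mu_1|^2$ excludes those that resemble case (i). It remains to show that the two cases cannot occur together.

\subsection{Unique continuation}
Give $\det E$ a smooth connection and write, locally, $S=S^+\otimes(\det E)^{1/2}$. The bundle $\operatorname{Sym}^2S$ is globally defined, and contains the cone $\mathcal K$ of squares. A {\em two-valued spinor} is a bounded $W^{1,2}$ section $v$ of $\operatorname{Sym}^2S$ with values in $\mathcal K$. We write $v=\phi\otimes\phi/|\phi|$. Where $v\neq0$, the chain rule defines $\phi$ and $\nabla\phi$ almost everywhere, up to a common sign. Where $v=0$ we set both equal to zero. Then $|\nabla\phi|$ is comparable to $|\nabla v|$.

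\begin{lemma}\label{L:ucp}
If a two-valued spinor satisfies $|D\phi|\leq C|\phi|$ almost everywhere, and vanishes on a set of positive measure, then it is zero.
\end{lemma}
\begin{proof}
Choose a map $\Lambda\colon\operatorname{Sym}^2S\to\mathcal K$ that is the identity on $\mathcal K$, positively homogeneous of degree one, and smooth away from $0$. (Multiply the projection of a conical tubular neighborhood by a cutoff.) If smooth sections $v_k$ converge to $v$ in $W^{1,2}$, then so do the $\Lambda(v_k)$. Each of these is in turn the limit of $\vartheta(j|\Lambda(v_k)|)\Lambda(v_k)$ as $j\to\infty$. Thus $\phi$ is approximated by smooth compactly supported spinors on open subsets, twisted by flat real line bundles, and $|\phi|$, $|\nabla\phi|$, $|D\phi|$ converge in $L^2$. Inequalities proved by integration by parts for such twisted spinors therefore hold for two-valued spinors. We use two.

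The first is $\|\nabla\phi\|^2\leq\|D\phi\|^2+C\|\phi\|^2$. Apply it to $\phi$ times a cutoff function, and use the Kato, Sobolev and H\"older inequalities. For concentric balls this gives
$$
\int_{B_r}|\phi|^2\leq C\big(r^{-4}\operatorname{vol}(B_r\cap\{\phi\neq0\})\big)^{1/2}\int_{B_{2r}}|\phi|^2.
$$
So at a density point of the zero set, $\int_{B_r}|\phi|^2$ decays faster than any power of $r$. This step follows~\cite{dFG}.

The second is a Carleman inequality. Let $r$ be the distance from a point, and put $t=-\log r$ and $w=t+e^{-t/2}$. There is an $r_0>0$, independent of the point, such that for $\lambda\geq1$ and $\phi$ supported in $\{0<r<r_0\}$,
\begin{equation}\label{E:carleman}
\lambda\int r^{-1/2}e^{2\lambda w}|\phi|^2\leq8\int r\,e^{2\lambda w}|D\phi|^2.
\end{equation}
To prove it, trivialize $S$ radially, and multiply $\phi$ by the square root of the volume density of the geodesic spheres. This gives a path $u(t)$ in $L^2(S^3)$. Up to a unitary factor, $rD$ becomes $\partial_t-B$, where $B(t)$ is the rescaled Dirac operator of the sphere. It is symmetric and uniformly elliptic, and the coefficients of $B'$ are $O(e^{-t})$. For $y=e^{\lambda w}u$ and $H=B+\lambda w'$ we have
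$$
\int\|(\partial_t-H)y\|^2dt=\int\Big(\|\partial_ty\|^2+\|Hy\|^2+\langle B'y,y\rangle+\tfrac\lambda4e^{-t/2}\|y\|^2\Big)dt.
$$
The Weitzenb\"ock formula on the spheres gives $|\langle B'y,y\rangle|\leq Ce^{-t}(\|Hy\|+\lambda\|y\|)\|y\|$. For small $r_0$ the right side above is thus at least $\frac\lambda8\int e^{-t/2}\|y\|^2dt$, which is~\eqref{E:carleman}.

Apply~\eqref{E:carleman} at a density point, to $\phi$ cut off near $r=0$ and in the shell $r_0/2<r<r_0$. The inner cutoff can be removed because of the rapid decay. For large $\lambda$ the term coming from $|D\phi|\leq C|\phi|$ is absorbed on the left. Since $w$ decreases with $r$, letting $\lambda\to\infty$ shows that $\phi=0$ on $B_{r_0/2}$. As $Z$ is connected, $\phi=0$.
\end{proof}

\begin{proposition}\label{P:bound}
The spinors of all monopoles, of all levels, are uniformly bounded.
\end{proposition}
\begin{proof}
Otherwise there are monopoles with $R_k=\|\Phi_k\|_{L^2}\to\infty$. Put $\Psi_k=\Phi_k/R_k$. By~\eqref{E:energy}, $\Psi_k$ is bounded in $L^\infty$ and $\nabla\Psi_k$ in $L^2$, while
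$$
\|\mu_0(\Psi_k)\|_{L^2}\to0,\qquad\tau_kR_k^2\|\mu_1(\Psi_k)\|^2_{L^2}\leq C.
$$
Since $b>a$, Lemma~\ref{L:cones} bounds $\|\beta(\Psi_k)\|_{L^2}$ away from zero. The same is then true of $\|\mu_1(\Psi_k)\|_{L^2}$, because $\beta$ vanishes wherever $\mu_0$ and $\mu_1$ do. Hence
\begin{equation}\label{E:small}
\tau_kR_k^2\leq C.
\end{equation}
So the connections on $\det E$ have uniformly bounded self-dual curvature. After gauge transformations, a subsequence of them converges in $C^0$.

Put $v(\Psi)=\sqrt2\,\beta(\Psi)/|\Psi|$, a Lipschitz function of $\Psi$. The sections $v_k=v(\Psi_k)$ are bounded in $L^\infty$ and in $W^{1,2}$. Pass to a subsequence so that $v_k\to v$ weakly and almost everywhere, and $\mu_0(\Psi_k)\to0$ almost everywhere. By Lemma~\ref{L:cones}, $v$ is a two-valued spinor $\phi$, and it is not zero. At almost every point where $v\neq0$, all limits of the $\Psi_k$, taken in unitary frames, are of type (i).

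We claim that $D\phi=0$ for the limiting connection. At a value $\Psi_j=\phi\otimes e_j$ of type (i), consider a variation $\xi_j=\sum_i\xi_{ji}\otimes e_i$. The resulting variation of $v(\Psi)$ is that of $\phi\otimes\phi/|\phi|$ in the direction $\frac12(\xi_{11}+\xi_{22})$, and the map $\xi\mapsto\xi_{11}+\xi_{22}$ commutes with Clifford multiplication. Let $\sigma_v$ be the bounded measurable bundle map that projects orthogonally to $T^*Z\otimes T_v\mathcal K$ and there satisfies $\sigma_v(\nabla v)=D\phi\otimes\phi$; it is zero where $v=0$. Since $D_{A_k}\Psi_k=0$, the computation just made shows that $|\sigma_v(\nabla v_k)|\leq c_k|\nabla\Psi_k|$, where the functions $c_k$ are uniformly bounded and tend to $0$ almost everywhere. So $\sigma_v(\nabla v_k)\to0$ in $L^1$. Its weak limit is $\sigma_v(\nabla v)$, which proves the claim.

For the smooth reference connection we get $|D\phi|\leq C|\phi|$. By Lemma~\ref{L:ucp}, $v\neq0$ almost everywhere. Hence $\gamma(\Psi_k)\to0$ almost everywhere, and $b/(a+\epsilon)\to\infty$ along the sequence. Thus $\tau_k=1$ for large $k$, contradicting~\eqref{E:small}.
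\end{proof}

\section{From monopoles to a quadratic relation}\label{S:relation}
We may assume that $\SW$ is not identically zero. Let $2\delta$ be the largest value of $d(\s)$ with $\SW(\s)\neq0$. Put $S(\s)=\SW(\s)$ if $d(\s)=2\delta$, and $S(\s)=0$ otherwise.

\begin{proposition}\label{P:relation}
Suppose that $d(\s)=d(\s')=2\delta$ and that $n=2\delta-(\s-\s')^2$ is at least $2$. Then for every affine function $\psi$ on $H^2(Z;\R)$,
$$
\sum_{c\in H^2(Z;\Z)}S(\s+c)\,S(\s'-c)\,\psi(c)=0.
$$
\end{proposition}

We first show that this is enough.

\begin{proof}[Proof of Theorem~\ref{T:constraint}]
For a character $\zeta$ of $H^2(Z;\Z)$ and a real class $K$, put $S_\zeta(K)=\sum_{c_1(\s)=K}\zeta(\s-\s_0)S(\s)$. Multiply the relation by $\zeta(\s-\s_0)\zeta(\s'-\s_0)$, and sum over the $\s'$ with a given real Chern class. For $K$ and $K'$ in the support of $S_\zeta$, we get
\begin{equation}\label{E:relation}
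\sum_{K_1+K_2=K+K'}S_\zeta(K_1)S_\zeta(K_2)\psi(K_1)=0\qquad\text{if }2\delta-\tfrac14(K-K')^2\geq2.
\end{equation}
Some $S_\zeta$ is non-zero. If $\delta\geq1$, take $\psi=1$, and let $K=K'$ be a vertex of the convex hull of its support. Then~\eqref{E:relation} reads $S_\zeta(K)^2=0$, which is false. So $\delta=0$ and $S_1=\overline{\SW}$.

Let $\Pi$ be the convex hull of the support of $\overline{\SW}$. All points of the support have square $2\chi+3\sigma$. Suppose that an edge $[K,K']$ of $\Pi$ has $(K-K')^2<0$. The square is strictly concave along this edge, so the support meets the edge only in its endpoints. Since the intersection form is even, $\frac14(K-K')^2\leq-2$, and~\eqref{E:relation} applies. Its only terms are $(K,K')$ and $(K',K)$. Choosing $\psi(K)=1$ and $\psi(K')=0$ gives a contradiction.

So adjacent vertices satisfy $K\cdot K'\leq K^2$. For each vertex $K$, the linear function $K\cdot(-)$ on $\Pi$ therefore has its maximum at $K$. By convexity, the product of any two points of $\Pi$ is at most $2\chi+3\sigma$.
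\end{proof}

\subsection{The circle action}
Take $E_0=L\oplus L'$, where $\s=\s_0+c_1(L)$ and $\s'=\s_0+c_1(L')$. Fix $p=6$ and a base point $*\in Z$. Let $\B_\ell$ be the space of $W^{1,p}$ configurations of level $\ell$ with $b>0$, modulo unitary gauge transformations. Where $\beta\neq0$ the spinors span $E$, so the gauge group acts freely. The circle acts on $\B_\ell$ by rotating $\Phi_2$. If a non-trivial rotation fixes a point, the eigenspaces of the corresponding gauge transformation split it. So the action is free away from the split configurations. These form a disjoint union of open subsets
$$
\U(\s_1,\s_2)=\{q_1\otimes q_2\not\equiv0\}\subset\B^*(\s_1)\times\B^*(\s_2),\qquad(\s_1,\s_2)=(\s+c,\s'-c).
$$
This inclusion is injective on homology, by general position: requiring $q_1\otimes q_2$ to vanish at $N$ given points defines a finite union of submanifolds of codimension $4N$.

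Let $\E\to\B_\ell$ be the bundle with fiber
$$
L^p(\mathfrak p(E))\oplus L^p(S^-\otimes E)^2\oplus(\det E_*)^{\oplus2\delta}\oplus\C^{n-2}.
$$
The circle acts with weight one on the second copy of $L^p(S^-\otimes E)$ and on the last two summands. The monopole equations, together with zero in the last two summands, define an equivariant Fredholm section $f$ of $\E$.

At a point of $\U(\s_1,\s_2)$, the diagonal part of the linearized monopole equations has index $d(\s_1)+d(\s_2)$. The off-diagonal part consists of the Dirac operators of $\s_1$ and $\s_2$, and of $d^*\oplus d^+$ twisted by $L_1\otimes L_2^{-1}$. The last has complex index $-(\s_1-\s_2)^2-\frac12(\chi+\sigma)$. So the off-diagonal part has complex index $\frac12(d(\s_1)+d(\s_2))-(\s_1-\s_2)^2$, and the circle acts on it with weights $\pm1$. Evaluating at $(\s,\s')$ shows that $f$ has index $4$ on $\B_0$. Lowering $c_2$ by one changes the index of $d_A^*\oplus d_A^+$ by $-8$, and the real index of each Dirac operator by $2$. Hence
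\begin{equation}\label{E:index}
f\text{ has index }4-4\ell\text{ on }\B_\ell.
\end{equation}

Over the fixed set, the invariant part of $\E$ consists of the diagonal terms and $(\det E_*)^{\oplus2\delta}$. So the Euler class of $f$ restricted to $\U(\s_1,\s_2)$, as a rational homology class, is
\begin{equation}\label{E:class}
(U_1+U_2)^{2\delta}\cap[M(\s_1)\times M(\s_2)]=\binom{2\delta}{\delta}S(\s_1)S(\s_2)\,[\mathrm{pt}].
\end{equation}
The equality holds because $U^{\delta+1}\cap[M(\s_j)]=0$. Call $\U(\s_1,\s_2)$ {\em good} if this class is non-zero, and {\em bad} otherwise. For good components the sum and the squares of the $c_1(\s_j)$ are fixed. So $(\s_1-\s_2)^2=(\s-\s')^2$, and they all lie in level $0$. Bad components may occur at any level. We will remove the zeros that lie in them, so that no gluing theory is needed. This calls for large perturbations that survive bubbling.

\subsection{Perturbations}
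Fix a configuration $x_0=(A^0,\Phi^0)$ with $b>0$ on a bundle $E^0$ of any level; we call it the {\em center}. For $x=(A,\Phi)$ on $E$, let $\Theta=\Theta(x)$ be the section of $\operatorname{Hom}(E^0,E)$ that minimizes
$$
I(\Theta)=\int_Z|\nabla\Theta|^2+|\Theta\Phi^0-\Phi|^2.
$$
Since $\Phi^0$ spans $E^0$ on an open set, the Kato and Poincar\'e inequalities make the quadratic part of $I$ coercive, uniformly in $x$. So $\Theta\in W^{2,p}$ is unique and depends smoothly on $x$. Its Euler--Lagrange equation gives $\Delta|\Theta|\leq|\Phi||\Phi^0|$, and hence $\sup|\Theta|\leq C\|\Phi\|_{L^4}$. The function
$$
\rho(x)=I(\Theta)+\int_Z|\Theta^*\Theta-1|^2
$$
vanishes exactly when $x$ is gauge equivalent to $x_0$, and $\Theta(x_0)=1$.

Define $\Theta_*\colon\E_{x_0}\to\E_x$ as follows. On the first summand it is $\omega\mapsto\Theta\omega\Theta^*$, and on spinors it is $\Theta$. On the determinant it is the value of $(1+\nabla^*\nabla)^{-1}\det\Theta$ at the base point. On trivial summands it is the identity.

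Let $\W_R=\{\int|\Phi|^4<R,\ b>1/R\}$, with $R$ so large that $\W_R$ contains all monopoles. Let $\kappa$ be a smooth bounded function of $\int|\Phi|^4$ and $b$, positive on $\W_R$ and zero elsewhere. A {\em basic perturbation} is the average over the circle of a section
\begin{equation}\label{E:basic}
x\mapsto\kappa(x)\,\xi(\rho(x))\,\Theta(x)_*v,
\end{equation}
where $\xi$ is a bump function at $0$, and $v\in\E_{x_0}$ is in $L^\infty$. It is smooth, uniformly bounded in $L^\infty$, and has compact derivative. If $x_0$ is split and $v$ is invariant, then $\rho$ is invariant and~\eqref{E:basic} is already equivariant. Shrinking the support of $\xi$ shows that the values of basic perturbations are dense in the fiber at each free point of $\W_R$. At a fixed point they are dense in the invariant part of the fiber.

By separability, countably many basic perturbations suffice for this. An {\em admissible perturbation} is a linear combination of countably many basic ones, supported in a common $\W_R$, whose coefficients decay so fast that it converges uniformly in $L^\infty$, and with all derivatives on bounded sets. By the Sard--Smale theorem, a generic small admissible perturbation makes the free zeros in $\W_R$ regular, and the fixed zeros regular within the fixed set.

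We say that configurations $x_k$ converge {\em weakly} to $x$ if their spinors and self-dual curvatures are uniformly bounded, and they converge to $x$, after bundle isomorphisms, locally uniformly off a finite set.

\begin{lemma}\label{L:compact}
The functions $\rho$ are continuous for weak convergence. Let $P_k\to P$ be a uniformly convergent sequence of admissible perturbations supported in $\W_R$, and let $f(x_k)=P_k(x_k)$. Then a subsequence has constant level, and converges weakly to a zero of $f-P$ of the same or higher level. If the level is the same, as it is when the $x_k$ are split, the convergence is in $\B_\ell$.
\end{lemma}
\begin{proof}
Suppose that $x_k\to x$ weakly. Then $\Theta(x_k)$ is bounded in $L^\infty$, and its covariant derivative in $L^2$. By interior estimates, a subsequence converges locally uniformly off the finite set, to a solution of the Euler--Lagrange equation for $x$. Points have zero capacity, so the limit is $\Theta(x)$. At the minimum $I=\|\Phi\|^2-\operatorname{Re}\langle\Theta\Phi^0,\Phi\rangle$, so $\rho(x_k)\to\rho(x)$ by dominated convergence. The determinant connections are bounded in $W^{1,p}$ on all of $Z$, modulo gauge, so $(1+\nabla^*\nabla)^{-1}\det\Theta$ converges uniformly. Hence admissible perturbations also converge, boundedly and almost everywhere. So does $\tau$.

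Now let $f(x_k)=P_k(x_k)$. Outside $\W_R$ this is the monopole equation, so $x_k\in\W_R$. Thus $\Phi$ is bounded in $L^4$, and~\eqref{E:tau} holds up to uniformly bounded errors. Testing the Weitzenb\"ock formula against $(|\Phi|-s)_+\Phi/|\Phi|$ gives
$$
\int\big|d(|\Phi|-s)_+\big|^2\leq C\int_{|\Phi|>s}(|\Phi|^2+1)
$$
for all $s>0$. De Giorgi iteration then bounds $\sup|\Phi|$, and hence $\sup|F_A^+|$. The Chern--Weil formula bounds the level and $\|F_A\|_{L^2}$.

By Uhlenbeck's theorem~\cite{uhlenbeck1}, applied as in~\cite[\S4.4]{DK}, a subsequence converges weakly in $W^{1,p}_{\mathrm{loc}}$ off the finitely many points where the curvature concentrates. The limit connection has finite energy and bounded self-dual curvature. So it extends as a $W^{1,p}$ connection on a bundle over $Z$, by~\cite{uhlenbeck2} and elliptic regularity. The spinors extend too, since $\Phi$ and $D_A\Phi$ are bounded. The limit has $b\geq1/R$, and it is a zero of $f-P$ by the first paragraph.

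The self-dual curvature converges in $L^2$, and the norm of the anti-self-dual curvature is lower semicontinuous. So $c_2$ cannot increase in the limit, and it is unchanged exactly when the curvature does not concentrate. In that case elliptic estimates give convergence in $W^{1,p}$. Split connections have curvature bounded in $L^p$, so theirs does not concentrate.
\end{proof}

\subsection{Removing the bad zeros}
\begin{lemma}\label{L:remove}
There are admissible perturbations $P_t$, depending affinely on $t\in\R^r$, and a smooth $\R^r$-valued function $g$ of $t$ and finitely many invariant functions $\rho$, with the following properties. The zeros of $g$ have bounded $t$. The fixed solutions of
\begin{equation}\label{E:system}
f(x)=P_t(x),\qquad g(x,t)=0
\end{equation}
are finite in number, are regular within the fixed set, and lie in good components. Their signed count in $\U(\s_1,\s_2)$ is $N\,S(\s_1)S(\s_2)$, where $N\neq0$ is independent of the component.
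\end{lemma}
\begin{proof}
Choose a small $P_0$ so that the fixed zeros of $f-P_0$ are regular. Those in the union $\U$ of the bad components form a compact oriented manifold $Y$, whose components may have different dimensions. By~\eqref{E:class} it is rationally null-homologous in $\U$. So there is a finite complex $Q\supset Y$, in which $Y$ is rationally null-homologous, with a map $Q\to\U$ that extends the inclusion. Enlarge $R$ so that the image lies in $\W_R$.

We first move this null-homology into a finite-dimensional space of solutions. By compactness there are finitely many centers $x_i\in\U$, with bump functions $\xi_i$, such that the following holds on a neighborhood $\mathcal O\subset\U\cap\W_R$ of the image of $Q$: at each point, for some $i$, $\xi_i(\rho_i)>0$ and $(\Theta_i)_*$ is invertible. Let $\mathcal P$ be the sum of the invariant parts of the $\E_{x_i}$. For $t\in\mathcal P$, let $P_t$ be $P_0$ plus the corresponding sections~\eqref{E:basic}. At each point of $\mathcal O$ the map $t\mapsto P_t(x)$ is onto the invariant part of $\E_x$. So
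$$
\mathcal N=\{(x,t)\in\mathcal O\times\mathcal P\mid f(x)=P_t(x)\}
$$
is a Banach manifold. The projection $\pi\colon\mathcal N\to\mathcal P$ is an oriented Fredholm map, and $Y=\pi^{-1}(0)$ is a regular fiber. Using a partition of unity and the inverses of the $(\Theta_i)_*$, we lift $Q$ to a map $j\colon Q\to\mathcal N$ that is the inclusion on $Y$.

Choose a finite-dimensional subspace $\mathcal P_1\subset\mathcal P$ of bounded sections that is transverse to $\pi$ along $j(Q)$. Near $j(Q)$, the map $\mathcal N\to\mathcal P/\mathcal P_1$ is then a submersion. Approximate $\pi j$ uniformly, relative to $Y$, by a map into a larger finite-dimensional space $\R^r$ of bounded sections; we take $r$ even and positive. By the implicit function theorem this small deformation, taken modulo $\mathcal P_1$, lifts to a deformation of $j$ relative to $Y$. So $Y$ is rationally null-homologous in the finite-dimensional oriented manifold $\mathcal N'$, consisting of the points of $\pi^{-1}(\R^r)$ where $\pi$ is transverse to $\R^r$.

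In $\mathcal N'$ the class of $Y$ is Poincar\'e dual to the pullback of the generator of $H^r(\R^r,\R^r-0)$. This pullback therefore vanishes in $H^r(\mathcal D,\partial\mathcal D;\Q)$, for some compact codimension-zero $\mathcal D\subset\mathcal N'$ with $Y$ in its interior. In other words, the rational cohomology class of the map $t/|t|\colon\partial\mathcal D\to S^{r-1}$ extends over $\mathcal D$. The rationalization of an odd sphere is an Eilenberg--Mac Lane space, and is a telescope of self-maps of the sphere. So for some $k\geq1$ the map
$$
h(t)=\big((t_1+it_2)^k,t_3,\ldots,t_r\big)
$$
extends from $\partial\mathcal D$ to a map $\mathcal D\to\R^r-0$.

Let $\mathcal F$ be the set of all fixed solutions of $f(x)=P_t(x)$ with $t\in\R^r$. It is proper over $\R^r$ by Lemma~\ref{L:compact}, and it contains $\mathcal N'$ as an open subset. Define $g_0\colon\mathcal F\to\R^r$ to be our extension on $\mathcal D$, and $h(t)$ elsewhere. It is continuous and proper, and has no zeros over bad components.

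The coordinates $t$ and the functions $\rho$ with split centers separate the points of $\mathcal F$. By the Stone--Weierstrass theorem we can approximate $g_0-h$ uniformly on $\mathcal F$ by a smooth function $g_1$ of finitely many of them, vanishing for large $|t|$. Composing $g_1$ with a map close to the identity that collapses a small ball, we may assume that $g_1=0$ near the good part of $\mathcal F$. Put $g=h+g_1-c$, where $c$ is a small regular value of $h$. There are still no zeros over bad components. Over a good component the zeros are $k$ slightly displaced copies of the zeros of $f-P_0$, with the same signs. So we may take $N=k\binom{2\delta}\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:relation}]
Add to~\eqref{E:system} a generic small admissible perturbation with values in $\E\oplus\R^r$. By Lemma~\ref{L:compact} and regularity, the fixed solutions move slightly and no new ones appear. The free solutions are now regular. By~\eqref{E:index}, in a level $\ell\geq1$ they form a manifold of dimension at most $0$ with a free circle action, so there are none. There are no fixed solutions in these levels either. Hence, by Lemma~\ref{L:compact}, the solution set $\mathcal M$ in level $0$ is compact. Away from finitely many fixed points it is a $4$-manifold with a free circle action.

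We recall two results of Donaldson~\cite[\S3]{donaldson}. The determinant line of $d_A^*\oplus d_A^+$ on $\mathfrak u(E)$ is orientable, compatibly with the gauge group. A splitting $E=L_1\oplus L_2$ orients it, by means of the complex structure on the off-diagonal part, and two splittings whose first summands differ by $c$ give orientations that differ by $(-1)^{c^2}$. The first result orients $\mathcal M$. In the second, the sign is $+1$ because our intersection form is even. The Dirac operators have the same index at all good components. So, up to one overall sign, the orientation at each fixed point is the product of its orientation within the fixed set and the complex orientation that the circle action gives to the normal directions.

Near a fixed point, a Kuranishi model presents $\mathcal M$ as the zero set of an equivariant map from a ball in $\C^{m+2}$ to $\C^m$, both of weight one. The map is regular away from the origin. Intersect its zero set with a generic small sphere, and divide by the circle. The result is a surface in $\C\mathrm P^{m+1}$, cut out by a section of $\mathcal O(1)^{\oplus m}$, and so homologous to a line. These surfaces, one for each fixed point, bound a compact oriented $3$-manifold in the free part of $\mathcal M/S^1$.

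We evaluate two kinds of class on this boundary. The first is the Euler class $e$ of the circle bundle. Its value on each surface is, up to an overall sign, the sign of the fixed point. The second is $c_2(\mathbb E)/y$, where $y\in H_2(Z)$ and $\mathbb E$ is the universal bundle, which descends to the quotient. At a fixed point the circle acts on $\mathbb E=L_1\oplus L_2$ with weights $0$ and $\pm1$. So on the corresponding surface $c_2(\mathbb E)/y=\pm\langle c_1(L_1),y\rangle\,e$, again with an overall sign. Each class has total value zero on the boundary. By Lemma~\ref{L:remove},
$$
\sum_cS(\s+c)S(\s'-c)=0,\qquad\sum_cS(\s+c)S(\s'-c)\,\langle c_1(L)+c,y\rangle=0,
$$
and together these give the proposition.
\end{proof}

\end{document}
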